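# Log-free Zero Density and Prime Number Theorems for Cusp Forms

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove a log-free zero density estimate with the exponent $\max(n,\frac83)+\varepsilon$ for the Dirichlet twists of any cuspidal $L$-function of degree $n\ge2$ over $\mathbb Q$. The Ramanujan conjecture is not assumed. It follows that the squares of Hecke–Maass eigenvalues at primes have the expected mean, to any prescribed accuracy, in every interval of length $x^{2/3+\varepsilon}$ and in every reduced residue class to a modulus up to $x^{1/3-\varepsilon}$, save for a bounded number of forms at each $x$. The main assertions are at the ends of the fifth and the sixth sections.

## 1. Introduction.

Let $V$ be a Hecke–Maass cusp form for $\mathrm{PSL}(2,\mathbb Z)$, with the spectral data $\nu_V$ and the Hecke eigenvalues $\tau_V(m)$. In [18] Motohashi showed that an exceptional zero of a Dirichlet $L$-function would repel the zeros of $L(s;V)$. He closed that work by announcing analogues of the theorems of Hoheisel and Linnik, namely lower bounds for
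$$\Theta_V(x,y;q,l)=\sum_{\substack{x<p\le x+y\\ p\equiv l \bmod q}}\tau_V^2(p)\log p,\qquad (l,q)=1,\quad y\le x. \tag{1.1}$$
The exceptional zero has since been excluded: Dirichlet $L$-functions do not vanish for $\operatorname{Re}s>\frac78$ ([20]; see also [15]). The problem of evaluating (1.1) remains.

One expects the value $y/\varphi(q)$. The known results [19], [14], [9] give this asymptotically only when $qx/y=x^{o(1)}$. There are two obstacles. First, the available log-free density estimates have very large exponents; those of [22] and [2] are $10^7$ times a power of the degree. Second, no zero-free region of a larger order than de la Vallée Poussin's is known for a general cusp form; see [23].

We shall remove the first obstacle. For any cuspidal representation $\pi$ of $\mathrm{GL}(n)$, $n\ge2$, with the analytic conductor $C$, we prove that
$$\sum_{\chi \bmod q}N(\sigma,T;\pi\otimes\chi)\ll \max(qT,C^B)^{(A+\varepsilon)(1-\sigma)},\qquad A=\max\big(n,\tfrac83\big), \tag{1.2}$$
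where $B=B(n,\varepsilon)$. Here $N(\sigma,T;\cdot)$ counts the zeros $\rho=\beta+i\gamma$ with $\beta\ge\sigma$, $|\gamma|\le T$. The exponent $A$ is the one that Heath-Brown [8] obtained for Dedekind zeta-functions without asking for a log-free bound.

The second obstacle can then be confined to a few forms. Given $x$ and $1\le R\le x$, all but $O(R)$ of the forms with $|\nu_V|\le x^c$ satisfy
$$\Theta_V(x,y;q,l)=\big(1+O(R^{-c})\big)\frac{y}{\varphi(q)}\quad\text{whenever}\quad qx^{2/3+\varepsilon}\le y\le x. \tag{1.3}$$
The exceptional forms do not depend on $y,q,l$. Moreover, every individual form obeys Linnik's theorem with the exponent $3+\varepsilon$ for all but $O(\log\log Q)$ of the prime moduli up to $Q$. Corresponding assertions hold in every degree.

We do not widen the zero-free region of any individual cusp form, and so we do not prove that the exceptional sets are empty.

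Constants implied by $\ll$ may depend on $n$ and on the small parameters $\varepsilon,\eta$. In Sections 2–5 the constants $c,c_0,c_1$, as well as $O$-constants in exponents, depend on $n$ only. The value of $c$ may change at each occurrence.

## 2. Automorphic $L$-functions.

Let $\pi$ be a unitary cuspidal representation of $\mathrm{GL}(n)$ over $\mathbb Q$, $n\ge2$, whose central character is trivial on the positive reals. We write
$$L(s,\pi)=\sum_{m\ge1}\frac{\lambda(m)}{m^{s}}=\prod_p\prod_{j=1}^n\Big(1-\frac{\alpha_j(p)}{p^{s}}\Big)^{-1},\qquad -\frac{L'}{L}(s,\pi)=\sum_{m\ge2}\frac{a(m)\Lambda(m)}{m^{s}},$$
and denote the coefficients of $1/L(s,\pi)$ by $\lambda^*(m)$. If $N_\pi$ is the conductor and $\mu_j$ are the archimedean parameters, then $C=C(\pi)=N_\pi\prod_j(3+|\mu_j|)$. By [16], [17],
$$|\alpha_j(p)|\le p^{1/2-\vartheta},\qquad \operatorname{Re}\mu_j\ge-\tfrac12+\vartheta,\qquad \vartheta=1/(n^2+1). \tag{2.1}$$
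The Hadamard factorisation of the Rankin $L$-function $L(s,\pi\times\tilde\pi)$ gives the standard bound
$$\sum_{m\ge2}|a(m)|^2\Lambda(m)m^{-1-u}\ll u^{-1}+\log C,\qquad u>0; \tag{2.2}$$
see [22]. This will be our substitute for the Ramanujan conjecture.

Let $\chi$ be any character mod $q$, and let $q_*$ be its conductor. By $\Pi=\pi\otimes\chi$ we mean the twist by the associated primitive character. We work with
$$L(s,\chi;\pi)=\sum_{m\ge1}\lambda(m)\chi(m)m^{-s}=L(s,\Pi)\prod_{p|q}L_p(s,\Pi)^{-1}.$$
This is entire, and by (2.1) it has the same zeros as $L(s,\Pi)$ in $\operatorname{Re}s\ge\frac12$. There are $O(\log(Cq(|t|+2)))$ of them with $|\gamma-t|\le1$. The functional equation reads
$$L(s,\chi;\pi)=\Delta(s)\,\overline{L(1-\bar s,\chi;\pi)}, \tag{2.3}$$
where $\Delta$ is regular for $\operatorname{Re}s\le\frac12$. For bounded $\sigma\le\frac12$ and any $\eta>0$ we have
$$\Delta(\sigma+it)\ll q^\eta\big(C^{n+1}q^n(|t|+2)^n\big)^{1/2-\sigma}. \tag{2.4}$$
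To see this, note that the conductor of $\Pi$ is at most $N_\pi q_*^n$ by [3], and apply Stirling's formula to the $\Gamma$-factors. For $p|q$ the ratio $L_p(1-s,\tilde\Pi)/L_p(s,\Pi)$ is $O(p^{n(1/2-\sigma)})$ by (2.1). It equals $1$ if $p|q_*$ and $p\nmid N_\pi$, and the product of the remaining $p$ divides $N_\pi q/q_*$.

Now let $0<\kappa\le\frac16$, put $H=1+\kappa\log C$, and abbreviate $L(s)=L(s,\chi;\pi)$. By Cauchy's inequality and (2.2),
$$\sum_{m\ge2}|a(m)|\Lambda(m)m^{-1-u}\ll\big(H/(\kappa u)\big)^{1/2},\qquad u\ge\kappa. \tag{2.5}$$
Given $s,s'$ with real parts $\ge1+\kappa$, we put $r=|s-s'|$ and integrate $L'/L$ along the polygon $s,\ s+r,\ s'+r,\ s'$. Then (2.5) gives
$$|\log L(s)-\log L(s')|\le c_0\big(H|s-s'|/\kappa\big)^{1/2}. \tag{2.6}$$
From this we obtain a convexity bound in which no logarithm is lost.

**Lemma 1.** *For $0\le u\le1$, $t\in\mathbb R$ and $\eta>0$,*
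$$\Big|\frac{L(1+\kappa-u+it)}{L(1+\kappa+it)}\Big|\ll\Big(C^{n+1}\big(q(|t|+2)\big)^{n+\eta}\Big)^{u/2}\exp\big(c(Hu/\kappa)^{1/2}\big). \tag{2.7}$$

*Proof.* Put $s_0=1+\kappa+it$. In the strip $-\kappa\le\operatorname{Re}s\le1+\kappa$ consider
$$f(s)=\frac{L(s)}{L(s_0)}\exp\Big(-2c_0\big(H(s_0-s)/\kappa\big)^{1/2}\Big),$$
with the principal branch. There $\operatorname{Re}(s_0-s)^{1/2}\ge|s_0-s|^{1/2}/\sqrt2$. Thus $f$ is continuous and bounded on the strip and regular inside it. On the right edge $|f|\le1$ by (2.6). On the left edge (2.3), (2.4) and (2.6) give
$$f(s)\ll\Big(C^{n+1}\big(q(|t|+2)\big)^{n+\eta}\Big)^{1/2+\kappa},$$
since the unused part of the exponential absorbs any power of $1+|\operatorname{Im}s-t|$. The three lines theorem ends the proof.

We apply Jensen's formula to the discs of radii $3\kappa$ and $6\kappa$ about $1+\kappa+it$. By (2.6) and (2.7), we get
$$\#\{\rho:\ \beta\ge1-\kappa,\ |\gamma-t|\le\kappa\}\ll1+\kappa\log\big(Cq(|t|+2)\big). \tag{2.8}$$

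## 3. Sieve tools.

We shall weight the integers with
$$\varpi(m)=\prod_{p|m}\min(1,\kappa\log p).$$

**Lemma 2.** *Let $\kappa\log X$ be sufficiently large. There exist real $\theta_d$, supported on $d\le X$ and with $|\theta_d|\le1$, such that for all $m$ and $q$*
$$\sum_{d|m}\theta_d\ge\varpi(m),\qquad 0\le\frac{\varphi(q)}q\sum_{(d,q)=1}\frac{\theta_d}{d}\ll\kappa. \tag{3.1}$$

*Proof.* Let $\theta^+_d$ be the upper bound weights of level $X$ in the fundamental lemma of the sieve [11, Lemma 6.3], for the primes below $z=e^{1/\kappa}$. They satisfy $|\theta_d^+|\le1$, and
$$\sum_d\theta_d^+g(d)\ll\prod_{p<z}(1-g(p))$$
for every multiplicative $g$ with $0\le g(p)\le1/p$. We put $\theta_d=\theta_d^+\prod_{p|d}(1-\varpi(p))$.

Form a random product $\mathcal P$ by including each $p<z$ independently with probability $1-\varpi(p)$. Then $\varpi(m)$ is the probability that $(m,\mathcal P)=1$. It is therefore at most the expectation of $\sum_{d|(m,\mathcal P)}\theta_d^+$, which is $\sum_{d|m}\theta_d$.

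The second expression in (3.1) is the mean value of the non-negative function $1_{(m,q)=1}\sum_{d|m}\theta_d$. By the fundamental lemma it is
$$\ll\prod_{p<z}\Big(1-\frac{1-\kappa\log p}{p}\Big)\ll\kappa .$$

The next lemma controls the mean squares of all the convolutions that will occur.

**Lemma 3.** *Let $e(m)\ge0$, $0<u\le1$, and define $g$ by*
$$\sum_{m\ge1}g(m)m^{-s}=\exp\Big(\sum_{m\ge2}e(m)|a(m)|\frac{\Lambda(m)}{\log m}m^{-s}\Big).$$
*If $e(m)\le E$, then*
$$\sum_m g^2(m)m^{-1-u}\le\exp\big(cE^2(u^{-1}+\log C)\big). \tag{3.2}$$
*If $e(m)\le E\min(1,\kappa\log m)$, then*
$$\sum_m \frac{g^2(m)}{\varpi(m)}m^{-1-u}\le\exp\big(cE^2\kappa(u^{-1}+\log C)\big). \tag{3.3}$$

*Proof.* The Lebedev–Milin inequality [5, §5.1] states that $\sum_{j\ge0}b_jx^j=\exp(\sum_{j\ge1}a_jx^j)$ implies $\sum|b_j|^2\le\exp(\sum j|a_j|^2)$. Hence
$$\sum_{j\ge0}\frac{g^2(p^j)}{p^{j(1+u)}}\le e^{S_p},\qquad S_p=\sum_{j\ge1}\frac{e(p^j)^2|a(p^j)|^2}{jp^{j(1+u)}},$$
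and (3.2) follows from (2.2).

The $p$-factor in (3.3) is at most $1+(e^{S_p}-1)/\varpi(p)\le\exp(S_p/\varpi(p))$. Since $\min(1,jx)^2\le j^2x\min(1,x)$ for $x>0$, we have
$$\sum_p\frac{S_p}{\varpi(p)}\le E^2\kappa\sum_p\sum_{j\ge1}\frac{j|a(p^j)|^2\log p}{p^{j(1+u)}}.$$
To the terms with $j\le n^2+1$ we apply (2.2). The other terms sum to $O(1)$ by (2.1). This ends the proof.

## 4. Zeros close to the unit line.

Let $\eta>0$ be sufficiently small in terms of $n$. Let $\omega_0\ge\eta^{-4}$ be sufficiently large in terms of $\eta$, and let $D$ be large in terms of both. We assume that $T\ge2$, $qT\le D$ and $C\le D^{\eta^5}$, and put
$$X=D^\eta,\qquad \omega=\kappa\log X,\qquad w=\eta\omega/\kappa^2 .$$
In this section we suppose that
$$\omega\ge\omega_0,\qquad \kappa\le\eta/4;\qquad\text{hence}\quad H\le2\eta^4\omega. \tag{4.1}$$
We shall count the zeros of the functions $L(s,\chi;\pi)$, $\chi \bmod q$, with $\beta\ge1-\kappa$, $|\gamma|\le T$.

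The smoothing is done with
$$\Phi(t)=\frac1{2\pi i}\int_{(r)}t^ze^{wz^2}\frac{dz}z=\frac1{\sqrt{4\pi w}}\int_{-\infty}^{\log t}e^{-u^2/4w}\,du,\qquad r>0.$$
We have $0\le\Phi(t)\le\min(1,t^re^{wr^2})$ for any $r>0$, and $\Phi(t)\ge\frac12$ for $t\ge1$. On a vertical line $z=\kappa(b+iv)$,
$$|X^ze^{wz^2}|=\exp\big(b\omega+\eta\omega(b^2-v^2)\big). \tag{4.2}$$
By (4.1), for any of our constants $c$,
$$c\eta^{-2}H(1+v^2)\le\tfrac12\eta\omega(1+v^2). \tag{4.3}$$
Thus the decay in (4.2) will dominate every integrand below.

The mollifier is the entire function
$$M(s)=\sum_{d\ge1}\lambda^*(d)\chi(d)\Phi(X/d)d^{-s}=\frac1{2\pi i}\int_{(r)}\frac{X^ze^{wz^2}}{L(s+z)}\frac{dz}z,\qquad r>\max(0,1-\operatorname{Re}s).$$
We write $L(s)M(s)=\sum b(m)\chi(m)m^{-s}$. The coefficients do not depend on $\chi$, and
$$b(m)=\frac1{2\pi i}\int_{(r)}b_z(m)X^ze^{wz^2}\frac{dz}z,\qquad \sum_m \frac{b_z(m)}{m^{s}}=\exp\Big(\sum_{m\ge2}(1-m^{-z})\frac{a(m)\Lambda(m)}{m^s\log m}\Big). \tag{4.4}$$
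Here $b(1)=\Phi(X)$. For $m>1$ we have $b_0(m)=0$, so the line of integration may be moved across the origin.

We have $|1-m^{-z}|\le|z|(\log m)\max(1,m^{-\operatorname{Re}z})$. Together with (2.5) this shows that
$$\sum_m|b_z(m)|m^{-1-\kappa}\ \ (\operatorname{Re}z=\kappa)\quad\text{and}\quad\sum_m|b_z(m)|m^{-1-3\kappa}\ \ (\operatorname{Re}z=-2\kappa)$$
are both at most $\exp(cH|z|/\kappa)$. Taking $r=\kappa$ and $r=-2\kappa$ in (4.4), we get respectively
$$\sum_m|b(m)|m^{-1-\kappa}\ll e^{2\omega},\qquad\sum_{1<m\le X^{1/4}}|b(m)|m^{-1+\kappa}\ll X^\kappa e^{-2\omega+O(\eta\omega)}\ll e^{-\omega/2}. \tag{4.5}$$

Let $\rho$ be one of our zeros, and consider
$$I=\sum_{m\ge1}b(m)\Phi(Y/m)\chi(m)m^{-\rho}=\frac1{2\pi i}\int_{(1)}L(\rho+\xi)M(\rho+\xi)Y^\xi e^{w\xi^2}\frac{d\xi}\xi .$$
As $L(\rho)=0$, we may move the contour to $\xi=\kappa(-1/\eta+iv)$. Put $s=\rho+\xi$ and $u=1+\kappa-\operatorname{Re}s$. Then $\kappa\le u\le(1/\eta+2)\kappa\le1$, and
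$$L(s)M(s)=\frac{L(s)}{L(s+u)}\cdot\frac1{2\pi i}\int_{(u)}\frac{L(s+u)}{L(s+z)}X^ze^{wz^2}\frac{dz}z .$$
We bound the first ratio by Lemma 1 and the second by (2.6). Since $e^{\omega/\eta}=D^\kappa$, each of
$$X^u,\quad C^u,\quad e^{wu^2},\quad e^{w(\kappa/\eta)^2},\quad\exp\big((Hu/\kappa)^{1/2}\big)$$
is $D^{O(\kappa)}$. Hence $L(s)M(s)\ll(1+|v|)^nD^{n\kappa/(2\eta)+O(\kappa)}$, and
$$I\ll D^{O(\kappa)}\big(D^{n/2}/Y\big)^{\kappa/\eta}.$$
We set $Y=D^{n/2}X^{c_1}$, with $c_1$ so large that $I\ll D^{-\kappa}$.

Next, let $Y_1=YX^{n+3}$. For $m>Y_1$ we have
$$m^{2\kappa}\Phi(Y/m)\le m^{2\kappa}(XY/m)^{\kappa/\eta}\le Y_1^{2\kappa}D^{-(n+2)\kappa}.$$
By the first bound in (4.5), these $m$ contribute $O(D^{-\kappa})$ to $I$. The term $m=1$ is at least $\frac14$. Since $D^{-\kappa}\le e^{-\omega}$ and $\omega\ge\omega_0$, the second bound in (4.5) now yields
$$\Big|\sum_{X^{1/4}<m\le Y_1}b(m)\Phi(Y/m)\chi(m)m^{-\rho}\Big|\ge\frac15 . \tag{4.6}$$

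We split the range in (4.6) into $O(1)$ pieces, each contained in an interval $(M,M^{1+\eta}]$ with $X^{1/4}\le M\le Y_1$. At each zero one of the pieces is $\gg1$. By (2.8), at the cost of a factor $O(1+\kappa\log D)=O(D^{\eta\kappa})$, it suffices to count pairs $(\rho_j,\chi_j)$, $1\le j\le J$, which belong to the same piece and satisfy $|\gamma_i-\gamma_j|\ge\kappa$ whenever $i\ne j$ and $\chi_i=\chi_j$.

Let $k$ be the least positive integer with $P=M^k\ge D^{2/3}$. Then $k\le3/\eta$ and
$$D^{2/3}\le P\le\max(D^{4/3},Y_1)\le D^{A/2+O(\eta)}. \tag{4.7}$$
Put $P_1=P^{1+\eta}$. Raising the piece to the $k$-th power, we get
$$\Big|\sum_{P<m\le P_1}f(m)\chi_j(m)m^{-\rho_j}\Big|\gg1,\qquad1\le j\le J, \tag{4.8}$$
where $|f|$ is bounded by the $k$-fold convolution of $|b|$.

To estimate $f$, we use (4.4) on the lines $z_i=\kappa(\eta+iv_i)$, $1\le i\le k$. The convolution of the $|b_{z_i}|$ is bounded by the function $g$ of Lemma 3 with
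$$e(m)=\sum_i|1-m^{-z_i}|\le E\min(1,\kappa\log m),\qquad E^2=4k\sum_i(1+v_i^2).$$
We apply (3.3) with $u=\eta\kappa$. By (4.3), the square root of its right side is at most $\exp\big(\frac12\eta\omega\sum_i(1+v_i^2)\big)$. Minkowski's inequality and (4.2) therefore give
$$\sum_m\frac{|f(m)|^2}{\varpi(m)m^{1+\eta\kappa}}\ll e^{4k\eta\omega}\ll D^{O(\eta\kappa)}. \tag{4.9}$$

Let $0\le W\le1$ be a smooth function which equals $1$ on $[\log P,\log P_1]$, vanishes at distance more than $1/\kappa$ from this interval, and has $W''\ll\kappa^2$. Note that $1/\kappa\le\log X$. We multiply the sums in (4.8) by suitable numbers of unit modulus, add them, and apply Cauchy's inequality in $m$. By (4.9) and Lemma 2,
$$J^2\ll D^{O(\eta\kappa)}\sum_{i,j\le J}|B_{ij}|,\qquad B_{ij}=\sum_m\Big(\sum_{d|m}\theta_d\Big)W(\log m)\psi(m)m^{-1+\xi}, \tag{4.10}$$
where $\psi=\chi_i\bar\chi_j$ and $\xi=2-\rho_i-\bar\rho_j$, so that $0\le\operatorname{Re}\xi\le2\kappa$.

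With $\widehat W(s)=\int W(u)e^{su}du$ and the Dirichlet $L$-function $L(s,\psi)$, we have
$$B_{ij}=\frac1{2\pi i}\int_{(1)}\widehat W(s)L(1+s-\xi,\psi)\sum_{d\le X}\frac{\theta_d\psi(d)}{d^{1+s-\xi}}\,ds .$$
We shift the contour to $\operatorname{Re}(s-\xi)=-\frac12$, where $\widehat W(s)\ll|s|^{-2}(P/X)^{-1/2+2\kappa}$. By the convexity bound for $L(s,\psi)$ and (4.7), the new integral is
$$\ll D^{1/4+O(\eta)}P^{-1/2}\ll D^{-1/12+O(\eta)} .$$
There is a pole, at $s=\xi$, only if $\chi_i=\chi_j$. By (3.1) its residue is
$$\ll\kappa|\widehat W(\xi)|\ll\kappa P_1^{2\kappa}\min\big(\log D,\ \kappa|\gamma_i-\gamma_j|^{-2}\big).$$
For fixed $i$ these residues sum to $O\big((1+\kappa\log D)P_1^{2\kappa}\big)$. Thus (4.10) becomes
$$J^2\ll JP^{2\kappa}D^{O(\eta\kappa)}+J^2D^{-1/12+O(\eta)}.$$
The last term is negligible, and (4.7) gives
$$\sum_{\chi\bmod q}N(1-\kappa,T;\pi\otimes\chi)\ll D^{(A+O(\eta))\kappa}. \tag{4.11}$$
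At $\omega=\omega_0$ the right side is $O(1)$. Hence, by monotonicity, (4.11) holds throughout $0\le\kappa\le\eta/4$.

## 5. The density theorem.

Away from the unit line we can afford to lose a small power of $D$, and the argument follows classical lines. We keep the assumptions on $q,T,C,D$, and write $F\lesssim G$ for $F\ll D^{O(\eta)}G$. We shall show that
$$\sum_{\chi\bmod q}N(\sigma,T;\pi\otimes\chi)\lesssim D^{A(1-\sigma)},\qquad\tfrac12\le\sigma\le1. \tag{5.1}$$
The left side is always $O(D\log D)$, so we may suppose that $\sigma\ge\frac58$. In this section $X=D^\eta$ and $Y=D^{n/2}$.

We need first the inequality
$$L(\tfrac12+it)\lesssim1+\max_{|v|\le\log D}\Big|\sum_{m\le XY}\lambda(m)\chi(m)m^{-1/2-\eta-i(t+v)}\Big|,\qquad |t|\le T+\log^2D. \tag{5.2}$$
To prove it, write $L(\frac12+it)$ as the difference of the integrals of $L(\frac12+it+\xi)Y^\xi e^{\xi^2}/(2\pi i\xi)$ over $\operatorname{Re}\xi=\pm1$. Apply (2.3) in the second integral, and expand both into Dirichlet series. The terms with $m>XY$ are negligible, as we see on moving the contours far to the right and to the left, respectively, and using (2.4) and (3.2). For the other terms we move the contours to $\operatorname{Re}\xi=\pm\eta$. This produces the sum in (5.2) and its complex conjugate.

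Now put $b(m)=\sum_{d|m,\,d\le X}\lambda^*(d)\lambda(m/d)$. If $L(\rho)=0$ with $\beta\ge\sigma$, $|\gamma|\le T$, then
$$e^{-1/Y}+\sum_{m>X}\frac{b(m)\chi(m)}{m^\rho}e^{-m/Y}=\frac1{2\pi i}\int_{(1/2-\beta)}L(\rho+\xi)\sum_{d\le X}\frac{\lambda^*(d)\chi(d)}{d^{\rho+\xi}}\,\Gamma(\xi)Y^\xi d\xi .$$
We may truncate at $m\le Y\log^2D$ and $|\operatorname{Im}\xi|\le\log^2D$, and the sum over $d$ is $\lesssim1$. There are two cases.

(i) The sum over some range $M<m\le2M$, with $X\le M\lesssim Y$, is $\gg1/\log D$. We expand $(m/M)^{-\beta}$ in powers of $\beta$. It follows that for some integer $0\le j\le\log D$
$$\Big|\sum_{M<m\le2M}b(m)e^{-m/Y}\big(\log(m/M)\big)^j\chi(m)m^{-i\gamma}\Big|\gg\frac{M^\sigma}{\log D}.$$

(ii) We have $|L(\frac12+it)|\gtrsim Y^{\sigma-1/2}$ for some $t$ with $|t-\gamma|\le\log^2D$. By (5.2) there are then a dyadic $M\le XY$ and a point $t'$ with $|t'-\gamma|\le2\log^2D$ such that
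$$\Big|\sum_{M<m\le\min(2M,XY)}\lambda(m)(M/m)^{1/2+\eta}\chi(m)m^{-it'}\Big|\gtrsim M^{1/2}Y^{\sigma-1/2}\gtrsim M^\sigma .$$
The sum is trivially $\lesssim M$, so $M\gtrsim Y^{2\sigma-1}$. In particular $M\ge D^{1/5}$.

Losing a power of $\log D$, we may fix one of these polynomials and count $J$ pairs $(t,\chi)$ at which it is large, the points belonging to the same $\chi$ being at least $1$ apart. We raise the polynomial to the least power $k$ with $P=M^k\ge D^{A/4}$. Then $P\lesssim D^{A/2}$. Also $k\le c/\eta$ in case (i), and $k\le c$ in case (ii). In either case the $k$-th power is $\gtrsim P^\sigma$ at our pairs. By (3.2) with $E=2k$ and $u=\eta$, the sum of the squared moduli of its coefficients is $\lesssim P$.

The hybrid mean value theorem and Huxley's large values theorem ([10]; [11, Chapter 9]) assert that under these conditions
$$J\lesssim P^{2-2\sigma}+D\min\big(P^{1-2\sigma},P^{4-6\sigma}\big).$$
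The first term is $\lesssim D^{A(1-\sigma)}$. So is the second, because $P\ge D^{A/4}$, and $A\ge\frac83$ implies
$$1+\tfrac14A(1-2\sigma)\le A(1-\sigma)\quad(\sigma\le\tfrac34),\qquad1+\tfrac14A(4-6\sigma)\le A(1-\sigma)\quad(\sigma\ge\tfrac34).$$
This proves (5.1).

We use (4.11) for $1-\sigma\le\eta/4$. For $1-\sigma\ge\eta/4$ we use (5.1) with $\eta^2$ in place of $\eta$, so that the loss is $D^{O(\eta^2)}\le D^{O(\eta(1-\sigma))}$. Bounded values of $D$ are trivial. Therefore we obtain

**Theorem 1.** *Let $n\ge2$, $A=\max(n,\frac83)$ and $\varepsilon>0$. There exists $B=B(n,\varepsilon)$ such that, for every cuspidal representation $\pi$ of $\mathrm{GL}(n)$ over $\mathbb Q$ as in Section 2, and all $q\ge1$, $T\ge2$, $\frac12\le\sigma\le1$,*
$$\sum_{\chi\bmod q}N(\sigma,T;\pi\otimes\chi)\ll\max\big(qT,C(\pi)^B\big)^{(A+\varepsilon)(1-\sigma)}.$$
*The implied constant depends on $n$ and $\varepsilon$ only.*

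## 6. Prime number theorems.

From now on $c>0$ is small and may depend on $\varepsilon$ as well. We consider
$$\Psi_\pi(x,y;q,l)=\sum_{\substack{x<m\le x+y\\ m\equiv l\bmod q}}a(m)\Lambda(m)$$
for large $x$, under the conditions
$$(l,q)=1,\qquad y\le x,\qquad(qx/y)^{A+\varepsilon}\le x,\qquad C(\pi)\le x^c. \tag{6.1}$$
They imply $y/q\ge x^{5/8}$. The truncated explicit formula gives, for each $\chi\bmod q$,
$$\sum_{x<m\le x+y}a(m)\chi(m)\Lambda(m)=-\sum_{\beta\ge1/2,\ |\gamma|\le x^2}\int_x^{x+y}u^{\rho-1}du+O(x^{1/2}\log^2x). \tag{6.2}$$
By (2.1), the error term covers the end points, the powers of primes dividing $q$, and all the zeros with $\beta<\frac12$. Each integral is $O\big(x^{\beta-1}\min(y,x/|\gamma|)\big)$.

We apply Theorem 1 with the exponent $A'=A+\varepsilon/3$, and put
$$U_0=q^{-1}x^{1/(A+2\varepsilon/3)}\ge x^{1+c}/y .$$
For $h\ge0$, the number of zeros with $|\gamma|\le U_0$ and $\beta\ge1-h/\log x$, summed over $\chi$, is $O(e^{(1-c)h})$. Hence the zeros with $|\gamma|\le U_0$ and $\beta\le1-h/\log x$ contribute $O(ye^{-ch})$ in total.

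For $U_0\le U\le x^2$, we use Theorem 1 when $1-\beta\le1/A'$, and the trivial count $O(qU\log x)$ otherwise. This gives
$$\sum_\chi\sum_{U<|\gamma|\le2U}x^{\beta-1}\ll\big(1+qUx^{-1/A'}\big)\log^2x .$$
Thus the zeros with $|\gamma|>U_0$ contribute
$$\ll\big(x/U_0+qx^{1-1/A'}\big)\log^3x\ll yx^{-c}.$$
Collecting these bounds, we have
$$\varphi(q)\Psi_\pi(x,y;q,l)\ll\sum_{\chi\bmod q}\ \sum_{\substack{\beta>1-h/\log x\\|\gamma|\le U_0}}\min(y,x/|\gamma|)+y\big(e^{-ch}+x^{-c}\big), \tag{6.3}$$
and the double sum has $O(e^h)$ terms.

It remains to see how rarely this sum is non-empty. Here the size of the density exponent is immaterial, and we quote Brumley–Thorner–Zaman [2]: there is a constant $c_n\ge1$ such that
$$\sum_{C(\Pi)\le Q}N(\sigma,T;\Pi)\ll(QT)^{c_n(1-\sigma)},\qquad Q,T\ge2,\quad\tfrac12\le\sigma\le1, \tag{6.4}$$
where $\Pi$ runs over the cuspidal representations of $\mathrm{GL}(n)$ normalised as in Section 2.

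Let $Z$ be large and $1\le R\le Z$, and put $h=(\log R)/((3n+2)c_n)$. Let $\mathcal E$ consist of those $\Pi$ with $C(\Pi)\le Z^{3n}$ whose $L$-function has a zero with $\beta>1-h/\log Z$, $|\gamma|\le Z^2$. Then $|\mathcal E|\ll R$ by (6.4). If $Z\le x\le Z^2$, only twists $\pi\otimes\chi$ in $\mathcal E$ can contribute to the double sum in (6.3). We have thus proved

**Theorem 2.** *Let $n\ge2$ and $\varepsilon>0$. There exists $c=c(n,\varepsilon)>0$ with the following property. For every large $Z$ and $1\le R\le Z$ there is a set $\mathcal E$ of $O(R)$ cuspidal representations of $\mathrm{GL}(n)$ such that*
$$\Psi_\pi(x,y;q,l)\ll R^{-c}\,y/\varphi(q)$$
*whenever $Z\le x\le Z^2$, the conditions (6.1) hold, and no twist of $\pi$ by a character mod $q$ lies in $\mathcal E$.*

We specialise this to Maass forms. We take $\pi=V$ and $\pi=\mathrm{sym}^2V$, for which $a(p)=\tau_V(p)$ and $a(p)=\tau_V^2(p)-1$, respectively. The latter representation is cuspidal by [7], and both have $C(\pi)\ll|\nu_V|^2$.

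These representations are unramified at every prime, so each member of $\mathcal E$ is a twist of at most one of them. Also, $\mathrm{sym}^2V$ determines $V$ up to a twist [21], and hence determines $V$. Thus $O(R)$ forms are exceptional.

We may discard the higher prime powers. In fact [13] gives $a(m)\ll x^{7/32}$ in both cases. The number of higher prime powers in the sum $\Psi_\pi$ is
$$\ll q^\eta\big(y/(q\sqrt x)+1\big)+x^{1/3},$$
so their contribution is $O(x^{-c}y/q)$.

Finally, for $qx^{2/3}\le y\le x$ we have
$$\sum_{\substack{x<p\le x+y\\ p\equiv l\bmod q}}\log p=\big(1+O(x^{-c})\big)\frac y{\varphi(q)}. \tag{6.5}$$
This follows from the argument that led to (6.3), applied to Dirichlet $L$-functions, with Huxley's bound $\sum_\chi N(\sigma,T;\chi)\ll(qT)^{12(1-\sigma)/5+\eta}$ from [10] and the absence of zeros with $\beta>\frac78$ from [20]. We are led to

**Corollary 1.** *Let $\varepsilon>0$, let $Z$ be large, and let $1\le R\le Z$. With $O(R)$ exceptions, every Hecke–Maass cusp form $V$ for $\mathrm{PSL}(2,\mathbb Z)$ with $|\nu_V|\le Z^c$ satisfies, for all $Z\le x\le Z^2$ and $(l,q)=1$,*
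$$\sum_{\substack{x<p\le x+y\\ p\equiv l\bmod q}}\tau_V^2(p)\log p=\big(1+O(R^{-c})\big)\frac y{\varphi(q)},\qquad qx^{2/3+\varepsilon}\le y\le x, \tag{6.6}$$
$$\sum_{\substack{x<p\le x+y\\ p\equiv l\bmod q}}\tau_V(p)\log p\ll R^{-c}\frac y{\varphi(q)},\qquad qx^{5/8+\varepsilon}\le y\le x. \tag{6.7}$$
*The constant $c>0$ and the implied constants depend on $\varepsilon$ only.*

Since one exceptional set serves the whole range $[Z,Z^2]$, few such sets cover a very long range of $x$. There are $\asymp K^2$ forms with $|\nu_V|\le K$. Taking $R=K^\delta$ and $Z=K^{2^j/c}$, $0\le j\le2K^\delta$, we get

**Corollary 2.** *Let $0<\delta<1$, and let $K$ be large. All but $O(K^{2\delta})$ of the forms with $|\nu_V|\le K$ satisfy (6.6) and (6.7) with $R=K^\delta$, simultaneously for all $x$ in the range*
$$K^{1/c}\le x\le\exp\exp(K^\delta).$$

For a single form we may place the exceptions among the moduli instead.

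**Corollary 3.** *Fix any $\pi$ as in Section 2, and $\varepsilon,\delta>0$. All but $O_{\pi,\varepsilon,\delta}(\log\log Q)$ of the primes $q\le Q$ satisfy*
$$|\Psi_\pi(x,x;q,l)|\le\delta x/\varphi(q)\qquad\text{for all }x\ge q^{A+\varepsilon}\text{ and }(l,q)=1.$$
*In particular, for any fixed $V$, all but $O_{V,\varepsilon,\delta}(\log\log Q)$ of the primes $q\le Q$ satisfy*
$$\big|\Theta_V(x,x;q,l)-x/\varphi(q)\big|\le\delta x/\varphi(q)\qquad\text{for all }x\ge q^{3+\varepsilon}\text{ and }(l,q)=1.$$

*Proof.* We may assume that $q$ is large. In (6.3) we fix $h$ so that $e^{-ch}$ is small compared with $\delta$, and then fix $U$ so that $e^h/U$ is also small. The zeros with $|\gamma|>U$ are then harmless.

Thus $q$ can fail only if some $L(s,\pi\otimes\chi)$, $\chi\bmod q$, has a zero with $\beta>1-h/\log q$, $|\gamma|\le U$. For large $q$ this $\chi$ is not principal, because $L(s,\pi)$ does not vanish on the unit line. Hence $\pi\otimes\chi$ has the conductor $N_\pi q^n$, and different $q$ yield different representations. By (6.4), each range $Z\le q\le Z^2$ contains $O(1)$ such primes. This proves the first assertion. The second follows from it in the same way as (6.6).

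## 7. Remarks.

Log-free density estimates originate with Linnik. For Dirichlet $L$-functions a small exponent near the unit line was attained by Jutila [12], who combined a mollifier with Halász's method and the sieve weights of Selberg and Motohashi. Section 4 follows that general plan. Our $\Phi(X/d)$ stands in for weights of the Barban–Vehov type, such as those of [18, Lemma 4]. The argument of Section 5 is essentially that of Heath-Brown [8]. For recent bounds in degree two that are not log-free, see [4].

The sieve in [18] carries the weight $\tau_V^2(m)$. This avoids the Ramanujan conjecture, but the quasi-orthogonality then rests on Rankin $L$-functions, whose degree is $n^2$ in general. In (4.10) we meet only Dirichlet $L$-functions, as the Hecke eigenvalues have been left in (4.9). Lemmas 1 and 3 allow this to be done without losing a logarithm or assuming a pointwise bound. The works [14], [22], [2] use Turán's power sum method instead, which accounts for their large exponents.

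The device of isolating the finitely many zeros nearest to the unit line is due to Gallagher [6] and Alford–Granville–Pomerance [1]. Corollary 3 is the automorphic counterpart of the theorem on progressions in [1]. The zero-free half-plane of [20] has been used only in (6.5), so Theorems 1 and 2 and the bound (6.7) are independent of it.

The main question left open is the removal of the exceptional forms. By (6.3), a fixed $\pi$ would satisfy $\Psi_\pi=o(y/\varphi(q))$ throughout (6.1) if, for each $h$, only finitely many zeros of its twists by primitive characters $\chi\bmod q$ had $(1-\beta)\log(q(|\gamma|+2))\le h$. Thus any unbounded widening of the classical zero-free region would give the asymptotic formula for that form in the full range (6.1).
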